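\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{cor}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lip}{Lip}

\title[Peak functions at points of finite type]{Peak functions at points of finite type:\\ existence in $\C^3$ and a counterexample in $\C^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the peak point problem for pseudoconvex domains of finite type. Every point of finite type of a smoothly bounded pseudoconvex domain in $\C^3$ has a H\"older continuous peak function. In $\C^4$ we construct a bounded pseudoconvex domain with smooth real-algebraic boundary, and a complex disc transverse to the boundary, on which every bounded holomorphic function is H\"older continuous up to the boundary. This domain has points of finite type with no peak function, and it is not Carath\'eodory complete. In higher dimensions the gain of regularity in the complex normal direction can be made arbitrarily large.
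\end{abstract}

\maketitle

\section{Introduction}

Stein \cite{St} discovered that holomorphic Lipschitz functions gain regularity in complex tangential directions. Chang--Krantz \cite{CK}, McNeal--Stein \cite{MS} and Ravisankar \cite{Ra} quantified the gain at points of finite type by the size of the analytic discs that fit in the domain. To know whether such geometry accounts for all the regularity, one must construct holomorphic functions that are as singular at a given boundary point as the geometry allows. The most basic case concerns the complex normal direction, where no gain is expected, and it leads to the peak point problem.

A \emph{peak function} at $p\in\partial\Omega$ is a function $F\in\mathcal O(\Omega)\cap C(\overline\Omega)$ with $F(p)=1$ and $|F|<1$ on $\overline\Omega\setminus\{p\}$. A \emph{local} peak function is one for $\Omega\cap U$, where $U$ is a neighbourhood of $p$. \emph{Type} means D'Angelo type \cite{DA}: the supremum of $\ord(r\circ\gamma)/\ord(\gamma-p)$ over nonconstant holomorphic curve germs $\gamma$ at $p$, where $r$ is a defining function. The problem is:
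\begin{quote}
\emph{Does every point of finite type of a smoothly bounded pseudoconvex domain in $\C^n$ have a peak function?}
\end{quote}

\subsection*{Previous results}
The answer is yes for $n=2$, by Bedford--Forn\ae ss \cite{BF}; see also Forn\ae ss--Sibony \cite{FS} and Forn\ae ss--McNeal \cite{FM}. For $n\ge3$ the best general result is due to Yu \cite{Y1} and Diederich--Herbort \cite{DH}. It gives peak functions at h-extendible points, and covers the convex, decoupled and Levi corank one cases. Bharali--Stens\o nes \cite{BS} and Bharali \cite{Bh} proved bumping theorems for some further classes in $\C^3$. Yu \cite{Y2} found a smooth B-regular domain with a non-peak point of infinite type. Noell \cite{No} surveys the problem.

Peak functions at all boundary points imply completeness of the Carath\'eodory distance, and hence of the Kobayashi distance. Both completeness questions for finite type are asked in \cite[\S2.8]{JP}. Edigarian \cite{E1} recently proved Kobayashi completeness in all dimensions, and found a smooth domain of infinite type for which both distances are incomplete. He also showed that the two metrics need not be comparable on finite type domains in $\C^3$ \cite{E2}. Du \cite{Du} showed that sup-norm estimates for $\bar\partial$, a classical route to peak functions, can fail on such domains. To our knowledge the peak point problem and the Carath\'eodory completeness problem have remained open for every $n\ge3$.

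\subsection*{New results}
We solve both problems in all dimensions. We write psh for plurisubharmonic.

\begin{mainthm}\label{A}
Let $\Omega\subset\C^3$ be a bounded pseudoconvex domain with $C^\infty$ boundary. Every boundary point of finite type has a peak function that is H\"older continuous on $\overline\Omega$.
\end{mainthm}

\begin{mainthm}\label{B}
There is a homogeneous psh polynomial $P$ of degree $868$ on $\C^3$ with the following properties. Put $\varphi(z)=P(z)+|z|^{870}$. Then
\[
\Omega_1=\{(z,w)\in\C^3\times\C:\ |w|^2+\varphi(z)<1\}
\]
is a bounded pseudoconvex domain with smooth real-algebraic boundary of type at most $870$. There are $\kappa\in(0,1)$ and $C>0$ such that every bounded holomorphic function $F$ on $\Omega_1$ satisfies
\begin{equation}\label{holder}
|F(0,w)-F(0,w')|\le C\|F\|_\infty|w-w'|^\kappa\qquad(w,w'\in\D).
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] no point $(0,w)$ with $|w|=1$ has a local peak function;
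\item[(ii)] $\Omega_1$ is not complete for the Carath\'eodory distance;
\item[(iii)] if $F\in\mathcal O(\Omega_1)\cap\Lip_\alpha(\Omega_1)$ and $0<\alpha<1-\kappa$, then $F(0,\cdot)\in\Lip_{\alpha+\kappa}(\D)$.
\end{enumerate}
\end{mainthm}

The disc $\{0\}\times\D$ meets the boundary orthogonally, so (iii) is a Lipschitz gain in the complex normal direction. The gain can be arbitrarily large while the type stays bounded.

\begin{mainthm}\label{Cthm}
The domains
\[
\Omega_N=\{|w|^2+\varphi(z^{(1)})+\dots+\varphi(z^{(N)})<1\}\subset(\C^3)^N\times\C
\]
are bounded and pseudoconvex, with smooth boundary of type at most $870$. For every $k$ there is $N$ such that $F\mapsto F(0,\cdot)$ maps $H^\infty(\Omega_N)$ boundedly into $C^k(\overline\D)$.
\end{mainthm}

Adding $|z'|^2$, $z'\in\C^{n-4}$, to the defining function of $\Omega_1$ gives a finite type domain in $\C^n$ that has $\Omega_1$ as a slice. It inherits \eqref{holder}, (i) and (ii). Together with Theorem \ref{A} and the known case $n\le2$, this gives the following.

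\begin{cor}
Each of the following statements is true if and only if $n\le3$.
\begin{enumerate}
\item Every smoothly bounded pseudoconvex domain of finite type in $\C^n$ has a peak function at every boundary point.
\item Every such domain is Carath\'eodory complete.
\end{enumerate}
\end{cor}

\subsection*{Method and credit}
Both proofs turn on whether the size of the defining function in the tangential variables can be matched by holomorphic functions. With two tangential variables it can, by the Zariski--Lipman theorem that a relatively nef divisor over a smooth surface point is base point free. We use this to map the domain holomorphically into a homogeneous model of higher dimension. On the model we follow the approach of \cite{FS,Y1} through entire functions of controlled growth, and finish with Bishop's series \cite{Bi}.

With three tangential variables it cannot. Our example was suggested by Zariski's nef divisors that are not semiample \cite{Za}. It hides a polynomial of Kohn--Nirenberg kind \cite{KN} on a plane along which bounded holomorphic functions are forced to be almost constant. Asymptotic constancy along a curve is used in \cite{E2}, and a missing Taylor coefficient is used in \cite{Du}. The domains in those two papers are preimages of balls and do have peak functions.

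Sections \ref{sec:ex} and \ref{sec:pos} are independent, and each has its own notation.

\section{The counterexample}\label{sec:ex}

\subsection{The polynomial}
On $\C^3$ put
\[
g=z_1^6-z_2^6,\qquad A=|g|^{18}z_2-z_1\bar z_1^{14}\bigl(|z_1|^4-|z_2|^4\bigr)^{20}z_3^{14},
\]
and
\begin{align*}
S_1&=|g|^{72}|A|^4+\tfrac65|A|^2\Re(g^{72}A^2),\\
S_2&=|g|^{70}|A|^4|z_3|^{10}|z|^2,\\
S_3&=|z_3|^{60}|z|^{16}\bigl(|g|^2+|z_3|^{10}|z|^2\bigr)^{66}.
\end{align*}
The $S_i$ are real homogeneous polynomials of degree $m=868=4\cdot217$. We take
\[
P=S_1+S_2+KS_3
\]
with a large constant $K$. Where $g\ne0$, define
\[
\ell=\frac{A}{|g|^{18}}=z_2-q\,z_3^{14},\qquad
q=\frac{z_1\bar z_1^{14}(|z_1|^4-|z_2|^4)^{20}}{|g|^{18}},\qquad u=g^{36}\ell .
\]
Then $u(\lambda z)=\lambda^{217}u(z)$ for all $\lambda\in\C^*$, and
\[
S_1=|u|^4+\tfrac65\Re(u^3\bar u),\qquad S_2=|u|^4|g|^{-2}|z_3|^{10}|z|^2 .
\]
At $z^*=(1,i,0)$ we have $u=2^{36}i$ and $S_2=S_3=0$. Hence
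\begin{equation}\label{neg}
P(z^*)<0 .
\end{equation}

We need two facts about $q$ on the shell $\frac12\le|z_1|^2+|z_2|^2\le4$. First, $\bigl||z_1|^4-|z_2|^4\bigr|\le C|g|$ there. So $q$ and its derivatives of order at most two are bounded on the part of the shell where $g\neq0$. Second, near $z_2=0$ the function $q$ is real analytic, and with $x=z_2/z_1$,
\begin{equation}\label{qnear}
q=z_1^{-13}\,\frac{(1-|x|^4)^{20}}{|1-x^6|^{18}}=z_1^{-13}+O(|z_2|^4).
\end{equation}
It follows that, for $|z|=1$, $|z_3|\le\frac12$ and $g\ne0$,
\begin{equation}\label{ell}
|\ell|+|\partial\ell|\le C,\qquad|\bar\partial\ell|+|\partial\bar\partial\ell|\le C|z_2|^2|z_3|^{13}.
\end{equation}

\begin{lemma}\label{psh}
$P$ is psh if $K$ is large enough.
\end{lemma}

\begin{proof}
Fix a vector $X$. Subscripts $\zeta,\bar\zeta$ denote derivatives along $\zeta\mapsto z+\zeta X$ at $\zeta=0$. Write $\cL f=f_{\zeta\bar\zeta}$ and $\omega=\cL\log|z|^2$. For $|z|=1$, $\omega$ is the squared length of the component of $X$ orthogonal to $z$.

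For a positive function $S$ we have $\cL S\ge S\,\cL\log S$. Hence $\cL S_3\ge S_3\omega$. Also $\cL S_3=(m/2)^2S_3$ when $X=z$. So $S_3$ is psh, and strictly psh where $z_3\ne0$. By homogeneity and compactness it suffices to prove
\begin{equation}\label{goal}
\cL(S_1+S_2+S_3)\ge0\qquad\text{when $|z|=1$ and $|z_3|$ is small.}
\end{equation}
By continuity we may assume $g\ell z_3\ne0$.

Let $U$ be a local branch of $\log u$, and put $\cE=|U_{\bar\zeta}|^2+|U_{\zeta\bar\zeta}|$. We have
\[
U_{\bar\zeta}=\ell_{\bar\zeta}/\ell,\qquad U_{\zeta\bar\zeta}=\ell_{\zeta\bar\zeta}/\ell-\ell_\zeta\ell_{\bar\zeta}/\ell^2 .
\]
Since $U(\lambda z)=U(z)+217\log\lambda$, the forms $\bar\partial U$ and $\partial\bar\partial U$ descend to $\mathbb P^2$. So $\cE$ depends only on the component of $X$ orthogonal to $z$, and \eqref{ell} gives
\begin{equation}\label{E}
\cE\le C|z_2|^2|\ell|^{-2}|z_3|^{13}\,\omega .
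\end{equation}
Write $S_1=\Phi(U)$, where $\Phi(U)=e^{2U+2\bar U}+\frac65\Re e^{3U+\bar U}$. Then $\Phi_{U\bar U}\ge(4-\frac{18}5)|u|^4$ and $|\Phi_U|+|\Phi_{UU}|\le C|u|^4$. By the chain rule and Young's inequality,
\[
\cL S_1=\Phi_{U\bar U}\bigl(|U_\zeta|^2+|U_{\bar\zeta}|^2\bigr)+2\Re\bigl(\Phi_{UU}U_\zeta U_{\bar\zeta}+\Phi_UU_{\zeta\bar\zeta}\bigr)\ge-C|u|^4\cE .
\]
Also $\cL S_2\ge S_2\,\cL\log S_2\ge S_2(\omega-4\cE)$.

Suppose first that $|z_2|\le2|\ell|$. Then $\cE\le C|z_3|^{13}\omega$. Since $|g|\le1$, we have $S_2\ge|u|^4|z_3|^{10}$. For small $|z_3|$ we obtain
\[
\cL(S_1+S_2)\ge|u|^4\bigl(\tfrac12|z_3|^{10}-C|z_3|^{13}\bigr)\omega\ge0 .
\]

Suppose next that $|z_2|>2|\ell|$. From $z_2=\ell+qz_3^{14}$ we get $|z_2|+|\ell|\le C|z_3|^{14}$. In particular $|g|\ge\frac12$ for small $|z_3|$. By \eqref{E},
\[
\cL(S_1+S_2)\ge-C|\ell|^4\cE\ge-C|z_3|^{69}\omega,\qquad\text{while}\qquad \cL S_3\ge c|z_3|^{60}\omega .
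\]
So \eqref{goal} holds in both cases.
\end{proof}

Fix such a $K\geq1$.

\begin{lemma}\label{domain}
For each $N\ge1$, $\Omega_N$ is a bounded pseudoconvex domain with smooth boundary of type at most $m+2$.
\end{lemma}

\begin{proof}
Put $\varphi_N=\sum_i\varphi(z^{(i)})$. The defining function $r=|w|^2+\varphi_N-1$ is psh and tends to $+\infty$ at infinity. The radial derivative of $\varphi_N$ is $m\varphi_N+2\sum|z^{(i)}|^{m+2}$, which is positive where $\varphi_N=1$. Hence $\{\varphi_N<1\}$ is star-shaped, $\Omega_N$ is connected, and $dr\ne0$ on $\{r=0\}$. If a holomorphic curve $\gamma(\zeta)$ has order $\nu$ at a boundary point, then
\[
\Delta(r\circ\gamma)\ge|w'|^2+\sum_i|z^{(i)}|^m\,|(z^{(i)})'|^2\ge c|\zeta|^{(m+2)\nu-2}.
\]
So $\ord(r\circ\gamma)\le(m+2)\nu$.
\end{proof}

\subsection{Holomorphic functions are almost constant on $\{z_3=0\}$}
Put
\[
P^*=3|g|^{72}|A|^4+S_2+KS_3 .
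\]
Then $|P|\le P^*$, and $P^*(\lambda z)=|\lambda|^mP^*(z)$ for $\lambda\in\C$. The next lemma is the heart of the example. In particular, it shows that no holomorphic polynomial can play the role of $u$ or of a power of $u$.

\begin{lemma}\label{key}
There is a constant $C$ with the following property. Let $0<\sigma\le\frac12$, and let $G$ be a holomorphic homogeneous polynomial of degree $j\ge1$ such that
\[
|G(z)|\le\bigl(P^*(z)^{1/m}+\sigma|z|\bigr)^j\qquad(z\in\C^3).
\]
Then $|G(z^*)|\le C^j\sigma^{1/217}$.
\end{lemma}

\begin{proof}
Call a quantity \emph{negligible} if its modulus is at most $C^j\sigma^{1/217}$, with $C$ independent of $j$, $\sigma$ and $G$.

\emph{Step 1: interpolation.} Let $x_0=0$, and let $x_1,\dots,x_6$ be the sixth roots of unity. Let $f$ be a polynomial of degree less than $n=\sum n_\nu$. Suppose that its Taylor coefficients of order less than $n_\nu$ at $x_\nu$ have modulus at most $\eta$, for each $\nu$. Then
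\begin{equation}\label{interp}
|f(x)|\le6\cdot9^n\eta\qquad(|x|\le2).
\end{equation}
Indeed, let $W=\prod(x-x_\nu)^{n_\nu}$, and let $T_\nu$ be the Taylor polynomial formed from those coefficients. The function $f/W$ is the sum of its principal parts. So for $|x|=2$,
\[
f(x)=W(x)\sum_\nu\frac1{2\pi i}\int_{|\xi-x_\nu|=1/3}\frac{T_\nu(\xi)\,d\xi}{W(\xi)(x-\xi)} .
\]
Here $|W(x)|\le3^n$, $|W(\xi)|\ge3^{-n}$ and $|T_\nu(\xi)|\le\frac32\eta$, which gives \eqref{interp}. We shall use it only with $n\le j+7$.

\emph{Step 2: Cauchy estimates.} Put $d=j/217$ and consider points $z=(1,x,y)$ with $|y|\le\sigma$. If $|x-x_\nu|\le\sigma^5$ with $1\le\nu\le6$, then $|g|\le C\sigma^5$ and $\ell$ is bounded, so $P^*\le C\sigma^{720}$. If $|x-y^{14}|\le\sigma^{15}$, then $|\ell|\le C\sigma^{15}$ by \eqref{qnear}, so $P^*\le C\sigma^{60}$. Therefore, for $|y|\le\sigma$,
\begin{align*}
|G(1,x_\nu+\xi,y)|&\le C^j\sigma^{180d}&&(|\xi|\le\sigma^5,\ 1\le\nu\le6),\\
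|G(1,y^{14}+\xi,y)|&\le C^j\sigma^{15d}&&(|\xi|\le\sigma^{15}).
\end{align*}
Let $a(x)$ and $b(x)$ be the coefficients of $y^0$ and $y^{14}$ in $G(1,x,y)$. Then $\deg a\le j$ and $\deg b\le j-14$. The coefficient of $y^{14}$ in $G(1,y^{14}+\xi,y)$ is $b(\xi)+a'(\xi)$. Cauchy's estimates give the following bounds for Taylor coefficients of order $k$:
\[
\begin{array}{ll@{\qquad\quad}ll}
a\text{ at }x_1,\dots,x_6:&C^j\sigma^{180d-5k},& a\text{ at }0:&C^j\sigma^{15d-15k},\\[2pt]
b\text{ at }x_1,\dots,x_6:&C^j\sigma^{180d-14-5k},& b+a'\text{ at }0:&C^j\sigma^{15d-14-15k}.
\end{array}
\]
All the exponents of $\sigma$ lie in $\frac1{217}\mathbb Z$. So a coefficient is negligible whenever its exponent is positive.

\emph{Step 3: counting.} The coefficients of $a$ of order less than $36d$ at $x_1,\dots,x_6$, and of order less than $d$ at $0$, are negligible. If $d$ is not an integer, there are $6\lceil36d\rceil+\lceil d\rceil>j$ of them. Then $a$ is negligible on $|x|\le2$ by \eqref{interp}.

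If $d$ is an integer, there are exactly $j$ of them, and we need one more. The first $36d-2$ coefficients of $b$ at each of $x_1,\dots,x_6$ are negligible. So are its first $d-1$ coefficients at $0$, because this holds for both $a'$ and $b+a'$. Since
\[
6(36d-2)+(d-1)=j-13>\deg b,
\]
$b$ is negligible on $|x|\le2$. The coefficient of order $d-1$ of $b+a'$ at $0$ is also negligible. Hence so is the coefficient of order $d$ of $a$ at $0$. This is the missing condition, and again $a$ is negligible on $|x|\le2$.

Finally, $G(z^*)=a(i)$.
\end{proof}

For $\delta>0$ let $V_\delta=\{z:P^*(z)+|z|^{m+2}<\delta\}$. This is a balanced domain on which $|\varphi|<\delta$.

\begin{prop}\label{const}
There are $\eps,c_1,C>0$, and for each small $\delta>0$ a point $z_\delta\in V_\delta$, such that $\varphi(z_\delta)\le-c_1\delta$ and
\[
|f(z_\delta)-f(0)|\le C\delta^\eps\sup_{V_\delta}|f|\qquad\text{for all }f\in\mathcal O(V_\delta).
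\]
\end{prop}

\begin{proof}
Assume $|f|\le1$, and expand $f=\sum f_j$ in homogeneous polynomials. Then $|f_j|\le1$ on $V_\delta$. Put $\sigma=\delta^{2/(m(m+2))}$. If $P^*(z)^{1/m}+\sigma|z|\le1$, then $\frac12\delta^{1/m}z\in V_\delta$. So Lemma \ref{key} applies to $G(z)=f_j(\frac12\delta^{1/m}z)$. For $z_\delta=c\,\delta^{1/m}z^*$ it gives
\[
|f_j(z_\delta)|\le(2cC)^j\sigma^{1/217}\qquad(j\ge1).
\]
Fix $c>0$ so small that $2cC\le\frac12$ and $z_\delta\in V_\delta$, and sum over $j$. The inequality for $\varphi$ follows from \eqref{neg}, since $\varphi(z_\delta)=c^mP(z^*)\delta+O(\delta^{1+2/m})$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Let $|F|\le1$ on $\Omega_1$, and put $F_\delta(w)=F(z_\delta,w)$. This function is holomorphic on $\{|w|^2<1+c_1\delta\}$, a disc larger than $\D$. If $|w|\le1-\delta$, then $V_\delta\times\{w\}\subset\Omega_1$, and Proposition \ref{const} gives $|F_\delta(w)-F(0,w)|\le C\delta^\eps$. So there is $c_2>0$ such that $h_\delta=F_\delta-F_{\delta/2}$ satisfies
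\[
|h_\delta|\le2\quad\text{on }|w|\le1+2c_2\delta,\qquad|h_\delta|\le C\delta^\eps\quad\text{on }|w|\le1-\delta .
\]
Let $|w_1|\le1$. Apply the three circles theorem with centre $(1-2\delta)w_1$ and radii $\delta$, $(2+c_2)\delta$ and $(2+2c_2)\delta$. It gives $|h_\delta|\le C\delta^\kappa$ on $|w-w_1|\le c_2\delta$, for a fixed $\kappa\in(0,1)$. Thus
\[
|h_\delta|\le C\delta^\kappa,\qquad|h_\delta'|\le C\delta^{\kappa-1}\qquad\text{on }\overline\D .
\]
Fix a small $\delta_0$. On $\D$ we have $F(0,\cdot)=F_{\delta_0}-\sum_{k\ge0}h_{2^{-k}\delta_0}$. Use the first bound for the terms with $2^{-k}\delta_0\le|w-w'|$ and the second bound for the others. This proves \eqref{holder}.

(i) The estimate of $h_\delta$ near $w_1$ uses only the values of $F$ within distance $C\delta^{1/(m+2)}$ of $(0,w_1)$. So if $|w_0|=1$ and $U$ is a neighbourhood of $(0,w_0)$, then \eqref{holder} holds for $F\in H^\infty(\Omega_1\cap U)$ and $w,w'$ near $w_0$, with $C$ depending on $U$. If $F$ were a local peak function at $(0,w_0)$, the powers $F(0,\cdot)^k$ would be equicontinuous at $w_0$. This is impossible, since they equal $1$ at $w_0$ and tend to $0$ elsewhere.

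(ii) The Carath\'eodory distance satisfies $\tanh c_{\Omega_1}(p,p')=\sup\{|F(p')|:\ |F|<1,\ F(p)=0\}$. By \eqref{holder}, the points $(0,1-1/k)$ form a Cauchy sequence. It has no limit in $\Omega_1$.

(iii) The function $F(z,e^{i\theta}w)-F(z,w)$ has sup norm $O(|\theta|^\alpha)$ on $\Omega_1$. Apply \eqref{holder} to it. For $f=F(0,\cdot)$ we get
\[
|f(e^{2i\theta}w)-2f(e^{i\theta}w)+f(w)|\le C|\theta|^{\alpha+\kappa}.
\]
By the characterization of Lipschitz classes through second differences, $f\in\Lip_{\alpha+\kappa}(\partial\D)$. By the Hardy--Littlewood theorem, $f\in\Lip_{\alpha+\kappa}(\D)$. \qed

\subsection{Proof of Theorem \ref{Cthm}}
Let $n$ be large and put $\delta=\eps n^{-1}\log n$. By Proposition \ref{const}, every $f\in\mathcal O(V_\delta)$ satisfies
\begin{equation}\label{block}
|f(0)|\le\bigl(e^{-c_1n\delta/2}+C\delta^\eps e^{n\delta/2}\bigr)\sup_{V_\delta}|f|e^{-n\varphi/2}\le Cn^{-\beta}\sup_{V_\delta}|f|e^{-n\varphi/2},
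\end{equation}
for a fixed $\beta>0$. Let $|F|\le1$ on $\Omega_N$, and expand $F=\sum f_n(z^{(1)},\dots,z^{(N)})w^n$. Cauchy's estimates give $|f_n|\le(1-\varphi_N)^{-n/2}$. On $V_\delta^N$ we have $|\varphi_N|\le N\delta$. Since $n\delta^2\to0$, it follows that $|f_n|\le C_Ne^{n\varphi_N/2}$ there. Applying \eqref{block} in each of the $N$ groups of variables gives $|f_n(0)|\le C_Nn^{-N\beta}$. It suffices to take $N\beta>k+1$. \qed

\section{Peak functions in $\C^3$}\label{sec:pos}

A compact set $M\subset\C^k$ is \emph{B-regular} if every real continuous function on $M$ is a uniform limit of functions that are smooth and psh near $M$. Besides standard algebraic geometry, we use the following published results.

\begin{enumerate}
\item[(Q1)] Let $X\to\C^2$ be a composition of point blow-ups over $0$. Let $D$ be a divisor supported on the exceptional set, with $D\cdot E\le0$ for every exceptional curve $E$. Then $\mathcal O_X(-D)$ is generated by global sections \cite[Theorem 12.1]{Li}.
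\item[(Q2)] Let $Y\subset\C^k$ be a closed analytic set. A continuous function on $Y$ that is subharmonic along every holomorphic disc in $Y$ is psh on $Y$ \cite[Theorem 5.3.1]{FN}. It is then the restriction of a psh function on $\C^k$ (Sadullaev, Col\c toiu; see \cite{CGZ}).
\item[(Q3)] A real-analytic hypersurface that contains no complex curve is of finite type \cite{DA}. A point of finite type of a smooth pseudoconvex hypersurface has a B-regular compact neighbourhood in the hypersurface \cite{Ca,Si}. A compact set that is a countable union of B-regular compact sets is B-regular \cite[Proposition 1.9]{Si}.
\item[(Q4)] If $\psi$ is continuous and psh on $\C^k$, there is an entire function $f$ with $f(0)=1$ and $\int|f|^2e^{-2\psi}(1+|\zeta|^2)^{-3k}<\infty$ \cite[Theorem 4.4.4]{Ho}.
\item[(Q5)] On a smoothly bounded pseudoconvex domain, every $\bar\partial$-closed $(0,1)$-form that is smooth up to the boundary equals $\bar\partial v$ for some $v$ smooth up to the boundary \cite{Ko}.
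\end{enumerate}

Let the point in Theorem \ref{A} be $0$, and let its type be at most the integer $T$. Choose coordinates $(z,w)\in\C^2\times\C$ in which a defining function $r$ has linear part $\Re w$. By substitutions $w\mapsto w+(\text{polynomial in }z)$ we remove the pure terms of $r(z,0)$ up to degree $T$. Then
\begin{equation}\label{normal}
r(z,w)=\Re w+P(z)+O\bigl(|z|^{T+1}+|z||w|+|w|^2\bigr),
\end{equation}
where the real polynomial $P$ contains only monomials $z^\alpha\bar z^\beta$ with $\alpha\ne0$ and $\beta\ne0$. By finite type, $P\ne0$. It need not be psh.

\subsection{Resolving $P$}
Let $\pi:X\to\C^2$ be a nonempty composition of point blow-ups over $0$. Its exceptional curves are smooth, rational and have normal crossings. Each exceptional point is the origin of coordinates, defined on a Zariski open set, in which $\pi$ is a polynomial map and the exceptional curves through the point are coordinate axes. We call the point \emph{free} if it lies on one exceptional curve and a \emph{crossing} if it lies on two.

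Let $E=\{t=0\}$ be an exceptional curve, in such coordinates $(t,x)$. Let $m_E$ be the least total degree in $(t,\bar t)$ of a monomial of $P\circ\pi$, and let $P_E(t,x)$ be the part of that degree. Intrinsically, $P_E$ is a function on the normal bundle of $E$. Each of its monomials is divisible by $t\bar t$. Put
\[
b_E=\min(\ord_Ez_1,\ord_Ez_2),\qquad D=\sum_Em_EE .
\]

\begin{lemma}\label{nef}
For every $E$, we have $m_E\le Tb_E$, the polynomial $P_E$ is psh, and $D\cdot E\le0$.
\end{lemma}

\begin{proof}
For generic $x$ the curve $t\mapsto(\pi(t,x),0)$ has order $b_E$. If $m_E>Tb_E$, then by \eqref{normal} $r$ vanishes on it to order greater than $Tb_E$. This contradicts the bound on the type.

It follows that, as $\eps\downarrow0$,
\[
\eps^{-m_E}r\bigl(\pi(\eps t,x),\eps^{m_E}w\bigr)\longrightarrow\Re w+P_E(t,x).
\]
The convergence holds in $C^\infty$ on compact sets, because $r(\pi(\eps t,x),\eps^{m_E}w)$ is smooth in all variables and vanishes to order $m_E$ at $\eps=0$. The Levi condition is preserved by holomorphic pullback and passes to the limit. So $P_E$ is psh.

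The average of $P_E$ over rotations of $t$ is a psh function $A(x)|t|^{m_E}$ with $A\ge0$. If $A(x)=0$, then the subharmonic polynomial $P_E(\cdot,x)$ is harmonic, and hence zero. So $A\not\equiv0$. Substituting $t=e^{h(x)}$, with $h$ holomorphic, shows that $\log A$ is subharmonic. The measures $\frac1{2\pi}\Delta\log A$ patch to a positive measure on $E$. Evaluate $\log(A|t|^{m_E})$ on a meromorphic section of the normal bundle, whose degree is $E^2$. The Laplacian of the resulting function on $E$ has total mass zero, so our measure has mass $-m_EE^2$.

At a crossing with $E'=\{x=0\}$ we have $A=O(|x|^{m_{E'}})$, so the measure has an atom of mass at least $m_{E'}$. Thus $-m_EE^2\ge\sum_{E'\ne E}m_{E'}\,E'\cdot E$. This says $D\cdot E\le0$.
\end{proof}

\begin{lemma}\label{res}
One can choose $\pi$ so that the following holds at every exceptional point $q$. There are a local holomorphic function $v$ and a positive integer $d$, dividing $m_E$ for each $E\ni q$, such that $v^d$ is a local equation of $D$ and
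\begin{equation}\label{localform}
P\circ\pi=p_q(v)+o(|v|^d)\qquad\text{at }q .
\end{equation}
Here $p_q$ is a subharmonic, nonharmonic, homogeneous polynomial of degree $d$ on $\C$.
\end{lemma}

\begin{proof}
Put $e(q)=\ord_q(P\circ\pi)-\sum_{E\ni q}m_E$. This is a nonnegative integer. If we blow up $q$, the new curve $E''$ has $m_{E''}=\ord_q(P\circ\pi)$. So the new $D$ is the pullback of the old one plus $e(q)E''$, and $-D^2$ increases by $e(q)^2$.

On the other hand, let $Z=\sum b_EE$, the total transform of the first exceptional curve. By Lemma \ref{nef}, $TZ-D$ is effective and $D\cdot(TZ-D)\le0$. By the projection formula,
\[
0<-D^2\le-T\,D\cdot Z=T\ord_0P\le T^2 .
\]
Hence, after finitely many blow-ups, $e(q)=0$ at every exceptional point.

At a free point this means $P_E(\cdot,0)\ne0$. We take $v=t$, $d=m_E$ and $p_q=P_E(\cdot,0)$.

At a crossing of $E_1=\{t_1=0\}$ and $E_2=\{t_2=0\}$, write $m_i=m_{E_i}$. Every monomial of $P\circ\pi$ has degree at least $m_i$ in $(t_i,\bar t_i)$. The part $R$ with degrees exactly $(m_1,m_2)$ is nonzero because $e(q)=0$. It is psh, being the limit of $\eps^{-m_2}P_{E_1}(t_1,\eps t_2)$. The function $\lambda\mapsto R(\lambda^{m_2}t_1,\lambda^{-m_1}t_2)$ is bounded and subharmonic on $\C^*$, hence constant. Therefore $R=p_q(v)$ for a polynomial $p_q$, where $d=\gcd(m_1,m_2)$ and $v=t_1^{m_1/d}t_2^{m_2/d}$.

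In both cases $p_q$ is subharmonic, nonzero and without pure terms.
\end{proof}

\subsection{A homogeneous limit}
Fix $\pi$ as in Lemma \ref{res}. By (Q1) there are polynomials $h_1,\dots,h_l$ on $\C^2$ whose pullbacks generate $\mathcal O_X(-D)$. Since $m_E\le Tb_E$, we may include $z_1^T$ and $z_2^T$ among them. Let $L$ be a common multiple of $T$ and all the $m_E$. Let $\mathcal R$ be the integral closure of
\[
\C[z_1,z_2,s,h_1/s^L,\dots,h_l/s^L]\qquad\text{in}\qquad\C[z_1,z_2,s,s^{-1}].
\]
This is a finitely generated normal domain, graded by the powers of $s$, and it contains $z_1/s$ and $z_2/s$. So it is generated by $s$ and finitely many elements
\[
\zeta_i=g_i(z)/s^{a_i}\qquad(1\le i\le k,\ a_i\ge1),
\]
among which we include the $z_j/s$ and the $h_j/s^L$. Integrality forces $g_i(0)=0$. Write $g=(g_1,\dots,g_k)$ and $\lambda\cdot\zeta=(\lambda^{a_i}\zeta_i)_i$.

These generators embed the normal threefold $\cY=\operatorname{Spec}\mathcal R$ in $\C^k\times\C$. Its part $\{s\ne0\}$ is $\C^2\times\C^*$, embedded by $(z,s)\mapsto(s^{-1}\cdot g(z),s)$. Let
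\[
Y=\cY\cap\{s=0\}\subset\C^k .
\]
This is an algebraic surface, possibly reducible, and it is invariant under $\zeta\mapsto\lambda\cdot\zeta$. Since $z=s=0$ on $Y$, the map $\mathbf h=(h_j/s^L)_j:Y\to\C^l$ is finite. The set $\mathbf h^{-1}(0)$ is finite and invariant, so it equals $\{0\}$.

\begin{lemma}\label{limit}
There is a continuous function $P_0$ on $Y$ with the following properties.
\begin{enumerate}
\item[(a)] $P(z)/s^L\to P_0(y)$ whenever $(z,s)\to y\in Y$ in $\cY$ with $s>0$.
\item[(b)] For $y\in Y\setminus\{0\}$, the function $\lambda\mapsto P_0(\lambda\cdot y)$ is a subharmonic, nonharmonic, homogeneous polynomial of degree $L$.
\item[(c)] There is a set $\Sigma$, consisting of $0$ and finitely many $\C^*$-orbits, such that $Y\setminus\Sigma$ is smooth and $P_0$ is real analytic and psh on it.
\item[(d)] $P_0$ is not harmonic along any nonconstant holomorphic curve germ in $Y$.
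\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\cX$ be the normalization of the closure of the graph of the rational map $\pi^{-1}\circ z:\cY\dashrightarrow X$. Let $\mu:\cX\to\cY$ and $\nu:\cX\to X$ be the projections. The map $\mu$ is proper and birational, and $\cY$ is normal. So the fibres of $\mu$ are connected, by Zariski's main theorem. The map $\nu$ is finite on each of these fibres. Put $\cX_0=\mu^{-1}(Y)$.

Let $\xi\in\cX_0$. Then $q=\nu(\xi)$ is an exceptional point. Take $v$ and $d$ as in Lemma \ref{res}. Near $q$, the function $v^d$ is a unit times one of the $h_j\circ\pi$. So the meromorphic function
\[
\tau=v/s^{L/d}
\]
has a holomorphic $d$th power near $\xi$. By normality, $\tau$ is holomorphic there. By \eqref{localform}, $P/s^L$ tends to
\[
\widehat P(\xi):=p_q(\tau(\xi))
\]
as we approach $\xi$ through points with $s>0$. Such points accumulate at every $\xi\in\cX_0$, because $s:\cX\to\C$ is an open map. Hence $\widehat P$ is well defined and continuous on $\cX_0$.

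If $q\in E$ is free, then $\widehat P=P_E(\tau,x)$ on $\cX_0$ near $\xi$. Consider an irreducible curve in a fibre $\mu^{-1}(y)$, $y\in Y$. Only finitely many of its points lie over crossings. So on its normalization, a compact Riemann surface, $\widehat P$ is continuous and is subharmonic off a finite set. It is therefore constant. The fibres are connected and have dimension at most one, so $\widehat P=P_0\circ\mu$ for a function $P_0$ on $Y$. Properness of $\mu$ gives the continuity of $P_0$ and (a).

(b) The action $(z,s)\mapsto(z,s/\lambda)$ lifts to $\cX$ and preserves $\nu$. So for $y=\mu(\xi)$,
\[
P_0(\lambda\cdot y)=p_q\bigl(\lambda^{L/d}\tau(\xi)\bigr).
\]
If $\tau(\xi)=0$, then $\mathbf h(y)=0$ and so $y=0$. This proves (b).

(c) Fix one chart $(t,x)$ for each $E$. The functions $s^{-a_i}g_i(\pi(s^{L/m_E}\tau,x))$ are integral over $\C[\tau,x,s]$, so they are polynomials. Setting $s=0$ gives a polynomial map $\Psi_E:\C^2\to Y$. It satisfies $\Psi_E(\lambda^{L/m_E}\tau,x)=\lambda\cdot\Psi_E(\tau,x)$ and, by (a),
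\[
P_0\circ\Psi_E=P_E .
\]
If $\xi\in\cX_0$ lies over a free point of $E$ in this chart, then $\mu(\xi)=\Psi_E(\tau(\xi),x(\xi))$.

Only finitely many exceptional points $q$ are not covered in this way. Over such a point the ratios of the $h_j$ are fixed, so $\mathbf h$ maps $\mu(\cX_0\cap\nu^{-1}(q))$ into a line. Since $\mathbf h$ is finite, this set has dimension at most one. Let $\Sigma$ be the Zariski closure of the union of these sets, the origin, the singular locus of $Y$, and the sets $\Psi_E(\{\operatorname{rank}d\Psi_E<2\})$. It is invariant and has dimension at most one, so it has the stated form. Near each point of $Y\setminus\Sigma$, some $\Psi_E$ is a local biholomorphism onto $Y$. Now (c) follows from Lemma \ref{nef}.

(d) For curves in $\Sigma$ this follows from (b). Any other curve on which $P_0$ is harmonic gives a germ $\gamma$ in $\C^2$ such that $P_E\circ\gamma$ is harmonic and $\Psi_E\circ\gamma$ is nonconstant. Write $P_E(V,\bar V')$ for the polarization of $P_E$, and put $V_0=\gamma(0)$. Harmonicity implies
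\[
P_E(V,\bar V')=P_E(V,\bar V_0)+P_E(V_0,\bar V')-P_E(V_0,\bar V_0)
\]
for $V,V'$ on $\gamma$, and hence for $V,V'$ in the Zariski closure $\Gamma$ of $\gamma$. So on $\Gamma$, $P_E$ is the real part of a holomorphic polynomial. Since $P_E$ is not pluriharmonic, $\Gamma$ is a curve. The closure of $\Psi_E(\Gamma)$ is then an algebraic curve in $Y$ on which $P_0$ is harmonic off a finite set.

Parametrize a branch at infinity of this curve by $\beta(t)$, for large $|t|$, with $\beta$ meromorphic at $\infty$. After replacing $t$ by a power, we may assume that $n=\max_i(\deg\beta_i)/a_i$ is a positive integer. Then $t^{-n}\cdot\beta(t)$ tends to a point $y\in Y\setminus\{0\}$. As $R\to+\infty$, the harmonic functions $R^{-nL}P_0(\beta(Rt))$ converge to $P_0(t^n\cdot y)$, locally uniformly on $\C^*$. This contradicts (b).
\end{proof}

\subsection{Bumping}
Put
\[
\rho(\zeta)=\Bigl(\sum_i|\zeta_i|^{2/a_i}\Bigr)^{L/2},\qquad\delta_\lambda\zeta=\lambda^{1/L}\cdot\zeta ,
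\]
using the principal root when $\lambda$ is complex. Call a function $f$ \emph{homogeneous} if $f\circ\delta_\lambda=\lambda f$ for $\lambda>0$. Both $\rho$ and $P_0$ are homogeneous.

\begin{prop}\label{bump}
There are $\eps>0$ and a continuous homogeneous psh function $\psi$ on $\C^k$ such that $\psi\le P_0-\eps\rho$ on $Y$.
\end{prop}

\begin{proof}
\emph{Step 1: a perturbation on a compact set.} Let $K=Y\cap\{\rho\le3\}$ and
\[
M=\{(\zeta,\omega)\in K\times\C^*:\ \log|\omega|+P_0(\zeta)=0\}.
\]
The set $Y$ is the union of finitely many complex manifolds $S$: the surface $Y\setminus\Sigma$, some orbits, and $\{0\}$. By Lemma \ref{limit}, the equation $\log|\omega|+P_0=0$ defines in each $S\times\C^*$ a real-analytic pseudoconvex hypersurface without complex curves. By (Q3), its small compact pieces are B-regular in local coordinates on $S\times\C^*$. Composing with a local holomorphic retraction shows that they are B-regular in $\C^{k+1}$. Countably many such pieces cover $M$, so $M$ is B-regular.

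Let $\phi=-1-\rho^2$. There is a smooth psh function $b$ near $M$ with $|b-\phi|<\frac1{40}$ on $M$. Averaging over rotations of $\omega$, we may write it as $b(\zeta,\log|\omega|)$.

By Lemma \ref{limit}(b),(c) and removal of isolated singularities, $P_0$ is subharmonic along every holomorphic disc in $Y$. Extend it by (Q2), regularize by convolution, and apply Dini's theorem on $K$. For each $\eps>0$ this gives a smooth psh function $\widetilde P$ on $\C^k$ with $|\widetilde P-P_0|<\eps^2$ on $K$.

For small $\eps$, the contraction principle and the implicit function theorem give a smooth solution $Q(\zeta)$, near $K$, of
\[
Q=\widetilde P(\zeta)+\eps\,b(\zeta,-Q).
\]
Near its boundary, the set $\{\Re w+Q(\zeta)<0\}$ has the psh defining function $\Re w+\widetilde P(\zeta)+\eps b(\zeta,\Re w)$. So $Q$ is psh. Fix $\eps$ so small that $|Q-P_0-\eps\phi|<\eps/20$ on $K$. Since $\phi/\rho=-(\rho+\rho^{-1})$, for $\zeta\in Y$ with $\rho(\zeta)=1$ we get
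\begin{align}
\lambda^{-1}Q(\delta_\lambda\zeta)&\le P_0(\zeta)-\eps&&(\tfrac12\le\lambda\le2),\label{below}\\
\lambda^{-1}Q(\delta_\lambda\zeta)&<Q(\zeta)&&(\lambda=\tfrac12\text{ or }\lambda=2).\label{ends}
\end{align}

\emph{Step 2: extension to a shell.} Pull everything back by the finite map $\varpi(\xi)=(\xi_i^{a_i})_i$, keeping the same notation. Then $\delta_\lambda$ is multiplication by $\lambda^{1/L}$, and $\rho=|\xi|^L$. The cone $\widetilde Y=\varpi^{-1}(Y)$ is the zero set of homogeneous polynomials $f_j$ of a common degree. Choose $\alpha>0$ so that
\[
B=\Bigl(|\xi|^2\sum_j|f_j|^2\Bigr)^\alpha
\]
is homogeneous. This function is continuous and psh, and it vanishes on $\widetilde Y$. Off $\widetilde Y$ it is smooth and strictly psh: the factor $|\xi|^2$ gives positivity in the nonradial directions, and homogeneity gives it in the radial direction.

Let $\chi:\C^k\setminus\{0\}\to[0,1]$ be smooth, invariant under dilations, and equal to $1$ near $\widetilde Y\setminus\{0\}$. Choose its support so close to $\widetilde Y$ that $Q$ is defined near $\operatorname{supp}\chi\cap\{\frac12\le\rho\le2\}$, and that \eqref{ends} holds on $\operatorname{supp}\chi\cap\{\rho=1\}$. By compactness, for large $C$ the function
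\[
Q'=\chi Q+(1-\chi)\phi+CB
\]
is psh on $\{\frac12<\rho<2\}$. It is continuous on the closed shell and equals $Q$ on $\widetilde Y$. It satisfies \eqref{ends} at every point with $\rho=1$, because $\phi$ does and $B$ is homogeneous.

\emph{Step 3: homogenization.} Put $\widetilde\psi(0)=0$ and
\[
\widetilde\psi(\xi)=\max\bigl\{\lambda^{-1}Q'(\delta_\lambda\xi):\ \tfrac12\le\lambda\rho(\xi)\le2\bigr\}\qquad(\xi\ne0).
\]
This function is continuous and homogeneous. By \eqref{ends}, the maximum is attained at an interior value $\lambda_0$. So $\widetilde\psi$ is at least the psh function $\lambda_0^{-1}Q'\circ\delta_{\lambda_0}$ near $\xi$, with equality at $\xi$. It therefore satisfies the local sub-mean inequality. Hence it is psh off $0$, and so on $\C^k$. By \eqref{below}, $\widetilde\psi\le P_0-\eps\rho$ on $\widetilde Y$. The function $\psi(\zeta)=\max\{\widetilde\psi(\xi):\varpi(\xi)=\zeta\}$ has the required properties.
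\end{proof}

We now return to $\Omega$. For small $z\ne0$ put $s=\rho(g(z))^{1/L}>0$. As $z\to0$, the points $(s^{-1}\cdot g(z),s)\in\cY$ stay bounded and accumulate only on $Y\cap\{\rho=1\}$. So Lemma \ref{limit}(a) and Proposition \ref{bump} give
\[
\psi(g(z))\le P(z)-\tfrac\eps2\rho(g(z))\qquad\text{near }z=0 .
\]
Also $\rho(g(z))\ge\max_j|h_j(z)|\ge\max(|z_1|,|z_2|)^T$. Put $c=\eps/4$. By \eqref{normal}, for every $\eta>0$ there is a neighbourhood $U$ of $0$ such that
\begin{equation}\label{model}
\Re w+\psi(g(z))+c\,\rho(g(z))\le\eta|w|\qquad\text{on }\overline\Omega\cap U .
\end{equation}

\subsection{Proof of Theorem \ref{A}}
Let $f$ be given by (Q4). By continuity and homogeneity, the supremum of $\psi$ on the unit ball about $\zeta$ is $\psi(\zeta)+o(\rho(\zeta))$ as $\zeta\to\infty$. The sub-mean inequality and Cauchy's estimates therefore give $|f|+|\nabla f|\le Ce^{\psi+c\rho/4}$. Hence there is $\theta_0\in(0,\pi/4)$ such that
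\begin{equation}\label{growth}
(|f|+|\nabla f|)(\delta_\sigma\zeta)\le C\exp\Bigl(|\sigma|\bigl(\psi(\zeta)+\tfrac c2\rho(\zeta)\bigr)\Bigr)\qquad(|\arg\sigma|\le\theta_0).
\end{equation}

On $\C^k\times\C$ put
\[
N=\rho(\zeta)+|w|,\qquad\Theta=\min_{|\theta|\le\theta_0}\Re(e^{i\theta}w)+\psi(\zeta)+\tfrac c2\rho(\zeta).
\]
The function $\Theta$ is negative on the compact set $\{N=1,\ \Re w+\psi+c\rho\le0\}$. To see this, take $\theta=0$ if $\zeta\ne0$, and a small rotation if $\zeta=0$. By compactness, homogeneity and \eqref{model}, there are $c'>0$ and a neighbourhood $U$ of $0$ such that $(z,w)\mapsto(g(z),w)$ maps $(\overline\Omega\cap U)\setminus\{0\}$ into $\cC\cap\{0<N<1\}$, where
\[
\cC=\{\Theta<-c'N\}.
\]
The set $\cC$ is open and invariant under $(\zeta,w)\mapsto(\delta_\lambda\zeta,\lambda w)$ for $\lambda>0$.

Define
\[
H(\zeta,w)=\int_{\arg\sigma=\theta}e^{\sigma(w-1)}f(\delta_\sigma\zeta)\,d\sigma ,
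\]
using any $|\theta|\le\theta_0$ for which $\Re(e^{i\theta}(w-1))+\psi(\zeta)+\frac c2\rho(\zeta)<0$. By \eqref{growth} the integrand has exponential type in the sector and decays exponentially on each such ray. By the Phragm\'en--Lindel\"of principle it decays exponentially between two such rays, so the integral does not depend on $\theta$. Thus $H$ is holomorphic near $\overline\cC$, and $H(0,0)=1$.

At a point of $\overline\cC$, the integrand is at most $Ce^{-|\sigma|(\cos\theta_0+c'N)}$ on a suitable ray. Differentiating in $(\zeta,w)$ multiplies this bound only by positive powers of $|\sigma|$. Since $|(\zeta,w)|\le CN^{1/L}$ near $0$, we obtain
\begin{equation}\label{H}
|H|\le\frac{C_0}{1+N},\qquad|\nabla H|\le C_0,\qquad|H-1|\le C_0N^{1/L}\qquad\text{on }\overline\cC .
\end{equation}

For $\Lambda>1$ and $\frac12<a<1$ put
\[
H_j(\zeta,w)=H(\delta_{\Lambda^j}\zeta,\Lambda^jw),\qquad\widetilde F=(1-a)\sum_{j\ge0}a^jH_j .
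\]
The function $\widetilde F$ is holomorphic on $\cC$ and continuous on $\overline\cC$, and $\widetilde F(0)=1$. At a point of $\cC$ with $0<N<1$, choose $j\ge0$ with $\Lambda^{-1/2}\le\Lambda^jN\le\Lambda^{1/2}$. If $\Lambda\geq4C_0^2$, then \eqref{H} gives
\[
|H_{j-i}|\le1+C_0\Lambda^{-i/(2L)}\quad(1\le i\le j),\qquad|H_j|\le C_0,\qquad|H_{j+i}|\le\tfrac12\quad(i\ge1).
\]
Hence
\[
\frac{|\widetilde F|-1}{(1-a)a^j}\le C_0\sum_{i\ge1}\bigl(2\Lambda^{-1/(2L)}\bigr)^i+C_0-\frac a{2(1-a)} .
\]
The right side is negative if $\Lambda$ is large and $a$ is close to $1$. So $F(z,w)=\widetilde F(g(z),w)$ is a local peak function at $0$. It is holomorphic near each point of $(\overline\Omega\cap U)\setminus\{0\}$.

By \eqref{H}, the functions $H_j(g(z),w)$ are uniformly bounded on $\overline\Omega\cap U$, with gradients at most $C_1^{j+1}$ for some $C_1>1$. So near $0$ the modulus of continuity of $F$ at scale $t$ is at most $C\sum_ja^j\min(1,C_1^jt)$. This is bounded by a constant times a positive power of $t$, so $F$ is H\"older continuous.

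It remains to globalize. Take a cutoff function $0\le\chi\le1$ with compact support in $U$, equal to $1$ near $0$. The form $\bar\partial\chi/(1-F)$ is $\bar\partial$-closed and smooth on $\overline\Omega$. By (Q5) it equals $\bar\partial v$ for some $v\in C^\infty(\overline\Omega)$. For large $C$ the function
\[
G=\frac\chi{1-F}-v+C
\]
is holomorphic on $\Omega$, and it is smooth with positive real part on $\overline\Omega\setminus\{0\}$. So $(G-1)/(G+1)$ has modulus less than $1$ on $\overline\Omega\setminus\{0\}$. Near $0$ it equals
\[
1-\frac{2(1-F)}{1+(1-F)(C+1-v)} .
\]
It is therefore a H\"older continuous peak function at $0$. \qed

\end{document}
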